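# Mond's conjecture holds up to dimension five and fails from dimension six on

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mond conjectured that the $\mathcal A_e$-codimension of a finitely determined germ $\mathbb C^n\to\mathbb C^{n+1}$ is at most its image Milnor number, with equality for weighted homogeneous germs. We give weighted homogeneous counterexamples for every $n\ge6$. We prove the conjecture for $n\le5$, and for germs of corank one in every dimension.

## 1. Introduction

Let $f:(\mathbb C^n,\Sigma)\to(\mathbb C^{n+1},0)$ be an $\mathcal A$-finite holomorphic multigerm, and let $\tau(f)$ be its $\mathcal A_e$-codimension. If $n\le14$ (Mather's nice dimensions), or if $f$ has corank one, then $f$ has a stabilisation. The image of a stable perturbation is homotopy equivalent to a bouquet of $n$-spheres, whose number is the *image Milnor number* $\mu_I(f)$.

**Conjecture** (Mond [M1], 1991). *We have $\tau(f)\le\mu_I(f)$, with equality if $f$ is weighted homogeneous.*

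**Previous results.**

- The conjecture holds for $n=1$ (Mond [M2]) and $n=2$ (de Jong–van Straten [JS], Mond [M1]).
- Fernández de Bobadilla, Nuño-Ballesteros and Peñafort-Sanchis [BNP] reduced it to the Cohen–Macaulayness of a Jacobian module. They also proved $\mu_I\le\tau$ for weighted homogeneous germs.
- There are results for germs of codimension one [CMW] and for augmentations [BO]. Sharland [Sh] verified examples of coranks two and three. Also, $\mu_I=0$ characterises stability [GN].
- In October 2026 Rimányi [R] proved the conjecture for corank-one monogerms with $n=3$. He records the general conjecture as open for $n\ge3$.

**New results.** Put $V=\mathbb C^3$, $W=\mathbb C^4$, $\mathbb H=\operatorname{Hom}(V,W)$, and
$$q:V\to W,\qquad q(a,b,c)=(bc,\ ac,\ ab,\ a^2+b^2+c^2).$$

**Theorem A.** *Let $n\ge6$, and let $A_1,A_2,A_3,B_1,\dots,B_{n-6}\in\mathbb H$ be general. For $x\in V$, $u\in\mathbb C^3$, $z\in\mathbb C^{n-6}$, set*
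$$f_n(x,u,z)=\Big(u,\ z,\ q(x)+\sum u_iA_ix+\sum z_j^2B_jx\Big).$$
*Then $f_n:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ is weighted homogeneous and $\mathcal A$-finite, it has a stabilisation, and*
$$\tau(f_n)\ge\mu_I(f_n)+4.$$

**Theorem B.** *Mond's conjecture holds for all $\mathcal A$-finite multigerms with $n\le5$. It holds for all $\mathcal A$-finite multigerms of corank at most one, for every $n$.*

**Method.** Our approach has a parallel in Pintér's thesis [P], based on joint work with Némethi. There a colength attached to a germ is read off from the punctured neighbourhood, where the germ is simple, and is compared with a stabilisation. Further invariants are computed by decomposing along the double point locus. We work with coherent cohomology in place of homotopy classes. The failure of the conjecture is governed by a cohomology group of the punctured neighbourhood, which we decompose along all the multiple point spaces. No theorem of [P] is needed.

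The decomposition combines Deligne's weight filtration [D] with the alternating forms of Goryunov and Mond [GM]. The depth argument in §6.1 is modelled on [G] and [CDFV]. Lemma 3.3 uses ideas of [MP] and [K]. For standard facts on stable maps we refer to [MN].

## 2. The defect

Let $n\ge3$, and let $F(x,t)=(f_t(x),t)$ be a stabilisation of $f$. Assume that all stable multigerms of the maps $f_t$ are equivalent to weighted homogeneous ones. This holds in the nice dimensions [BNP, §3] and in corank one.

Let $G(y,t)$ be a reduced equation of the image $\mathcal X$ of $F$. Put $g=G|_{t=0}$, with Jacobian ideal $J(g)$. Put $R=\mathcal O_{\mathbb C^{n+2},0}$ and $J_y=(\partial G/\partial y_1,\dots,\partial G/\partial y_{n+1})$.

By [BNP, §§3–4] there is a submodule $\mathsf M\subset R/J_y$, called $M_y(F)$ there, with the following properties.

1. $(R/J_y)/\mathsf M$ is supported on $\mathcal X$. It is an extension of Cohen–Macaulay modules of codimensions 2 and 3, either of which may be zero.
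2. $\dim\mathsf M/t\mathsf M=\tau(f)+\dim\big((g)+J(g)\big)/J(g)<\infty$.

Let $T\subset R/J_y$ be the submodule of elements supported at the origin.

**Proposition 2.1** (essentially [BNP]). *We have*
$$\tau(f)+\dim\frac{(g)+J(g)}{J(g)}=\mu_I(f)+\dim T/tT.\tag{1}$$
*An element of $R/J_y$ lies in $T$ if its support is contained in $\mathcal X$ and has codimension at least 4 in $\mathbb C^{n+2}$.*

*Proof.* By property 2, $\mathsf M$ is finite over $\mathbb C\{t\}$. By property 1, its torsion submodule is $T$.

At a point of $\mathcal X\setminus0$ the multigerm of $f_t$ is stable and weighted homogeneous, so property 2 at that point shows that $\mathsf M$ vanishes there. Off $\mathcal X$ it equals $R/J_y$. Its rank is therefore the sum of the Milnor numbers of $G(\cdot,t)$ off its zero set. By Siersma's theorem (see [BNP, §2]) this sum is $\mu_I(f)$, which proves (1).

An element as in the last assertion lies in $\mathsf M$ by property 1, so it is supported at the origin. ∎

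## 3. Logarithmic forms along the image of a Morin map

Let $\phi:M\to Y$ be a finite map of manifolds with $\dim Y=\dim M+1$ and image $X$. Call $\phi$ *Morin* if all its multigerms are stable of corank at most one. Near any point of $Y$, each branch then has the normal form $\{(y,\zeta):p=r=0\}$, where
$$p=\zeta^\ell+a_2\zeta^{\ell-2}+\dots+a_\ell,\qquad r=b_1\zeta^{\ell-1}+\dots+b_\ell.$$
The coefficients of all the branches together are part of a coordinate system on $Y$.

Let $H_k$ be the Hilbert scheme of length $k$ subschemes of fibres of $\phi$, and let $\mathcal T$ be its tautological rank $k$ bundle of algebras. Let $D^k\subset M^k$ be the closure of the set of tuples $(x_1,\dots,x_k)$ of distinct points with the same image. Put $D^0=Y$.

Locally, $H_k$ parametrises monic common factors of $p$ and $r$ on the branches, and $D^k$ orders their roots. Both are smooth of dimension $\dim Y-k$ or empty, and $H_k=D^k/\mathfrak S_k$ (see [MM]). The diagonals $\Delta_{ij}$ are divisors in $D^k$.

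Outside a set of codimension two, a point of $D^k$ either lies over a normal crossing point of $X$ or is a *cross-cap point*. The latter means that its fibre consists of one cross-cap $\{\zeta^2=a,\ c=b\zeta\}$ and $k-2$ transverse sheets.

Let $\mathcal A_k^j$ be the vector bundle on $H_k$ of $\mathfrak S_k$-alternating $j$-forms on $D^k$, and put $L=\mathcal A_k^0$. The Vandermonde determinant identifies $L$ with $\det\mathcal T$, and its pullback to $D^k$ with $\mathcal O(-\sum\Delta_{ij})$. We omit direct images under finite maps from the notation.

**Lemma 3.1.** *The sheaf $\Omega^i(\log X)$ has a filtration $\mathrm{Fil}_0\subset\dots\subset\mathrm{Fil}_i=\Omega^i(\log X)$ for which the iterated residue gives isomorphisms $\mathrm{Fil}_k/\mathrm{Fil}_{k-1}\cong\mathcal A_k^{i-k}$.*

*Proof.* Let $\mathrm{Fil}_k$ consist of the forms that lie in the $k$-th step of Deligne's weight filtration on the normal crossing locus. By Hartogs' theorem, $\mathrm{Fil}_0=\Omega_Y^i$. The $k$-fold residue of a form in $\mathrm{Fil}_k$ is an alternating form on the part of $D^k$ over that locus. It vanishes exactly when the form lies in $\mathrm{Fil}_{k-1}$.

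To extend the residue to $D^k$, it suffices to treat cross-cap points. There, blow up $b=c=0$. The total transform of $X$ has normal crossings, and its $k$ components meet in a copy of $D^k$. The pulled-back form is logarithmic, since this can be tested at general points of the components. Its residue is therefore holomorphic.

For surjectivity, take a manifold $Z$ that is finite and flat over $Y$, contains $M$ as the reduced divisor $r=0$, and is generically étale over $Y$ along $M$. Locally the disjoint union of the manifolds $\{p=0\}$ will do. For a holomorphic form $\beta$ on $Z$, put
$$\gamma(\beta)=\operatorname{Tr}_{Z/Y}\Big(\frac{dr}{r}\wedge\beta\Big).\tag{2}$$
This form is holomorphic off $X$ and logarithmic along $X$, with residue $\beta|_M$. So it lies in $\mathrm{Fil}_1$. Hence $\gamma(\beta_1)\wedge\dots\wedge\gamma(\beta_k)$ lies in $\mathrm{Fil}_k$. Up to sign, its residue is the alternation of $\beta_1(x_1)\wedge\dots\wedge\beta_k(x_k)$. Such forms span, because $D^k$ is a closed subspace of $M\times_Y\dots\times_YM$. ∎

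**Lemma 3.2.** *Let $V,W$ be any vector spaces, and suppose $M$ is cut out transversally in an open subset of $Y\times V$ by a $W$-valued function $\Psi$. Then $\mathcal A_k^j\cong\bigwedge^j\mathcal E\otimes L$, where $\mathcal E$ is a vector bundle with a resolution*
$$0\to W^*\otimes\mathcal T^\vee\xrightarrow{\,d\Psi\,}\Omega_Y^1|_{H_k}\oplus(V^*\otimes\mathcal T^\vee)\to\mathcal E\to0.\tag{3}$$

*Proof.* The alternating part of the permutation module $\mathcal O_{D^k}^{\oplus k}$ maps to $\mathcal T^\vee\otimes L$ by $(s_i)\mapsto\big(h\mapsto\sum s_ih(x_i)\big)$. This is an isomorphism off the diagonals. The basis $1,\zeta$ shows that it is also one at cross-cap points. Hence it is an isomorphism everywhere.

The forms $d\Psi(y,x_i)$ map $W^*\otimes\mathcal O_{D^k}^{\oplus k}$ to the conormal bundle of $D^k\subset Y\times V^k$, isomorphically off the diagonals. At a cross-cap point the cokernel is supported on the diagonal and generated by $d(\zeta_1+\zeta_2)$ and $db$. The transposition acts trivially on it. So this map is an isomorphism on alternating parts in codimension one, and hence everywhere. The alternating part of the conormal sequence now gives (3), with $\mathcal E=\mathcal A_k^1\otimes L^{-1}$.

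Finally, at a cross-cap point the alternating $j$-forms are $\zeta\,\Omega^j_{H_k}(\log\{a=0\})$. So the natural identification $\mathcal A^j_k=\bigwedge^j\mathcal E\otimes L$ holds in codimension one, and extends. ∎

Now suppose $\phi$ is obtained from a finite germ, or a finite weighted homogeneous map, by removing the origin of the target. The source ring $B$ is Cohen–Macaulay of codimension one over the target ring. It has a minimal free resolution $0\to P'\xrightarrow{\Lambda}P\to B\to0$. On $H_k$ define the vector bundle
$$\mathcal K=\ker(P\otimes\mathcal O_{H_k}\to\mathcal T).$$

**Lemma 3.3.** *There is an exact sequence*
$$0\to\mathcal K^\vee\to\mathcal K\to\mathcal N\to0,\tag{4}$$
*where $\mathcal N=\ker(B\otimes\mathcal O_{H_k}\to\mathcal T)$. The pullback of $\mathcal N$ to $D^k$ is $\mathcal O_{D^{k+1}}(-\sum_i\Delta_{i,k+1})$. In the graded case, the first map raises weights by the sum of the target weights minus the sum of the source weights.*

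*Proof.* Since $B$ is Gorenstein, $\Lambda^\vee$ is also a minimal presentation of $B$, with the stated shift. This identifies $P'^\vee$ with $P$ in such a way that both $\Lambda$ and $\Lambda^\vee$ map into $\mathcal K$. Thus $\Lambda$ factors as $P'\twoheadrightarrow\mathcal K^\vee\to\mathcal K\subset P$. The middle map has cokernel $\mathcal N$ and is generically invertible, so it is injective.

In the normal form, write $p=hp'$ and $r=hr'$, with $h$ the universal common factor. Then $\mathcal N=(h)/(p,r)\cong\mathcal O[\zeta]/(p',r')$, which gives the description of its pullback. ∎

## 4. The examples

Return to $V,W,q$ as in Theorem A, and consider
$$\Phi:V\times\mathbb H\to\mathcal Y=\mathbb H\times W,\qquad\Phi(x,A)=(A,\ q(x)+Ax).$$
Give $x$ and $A$ weight 1, and give $w\in W$ weight 2. Since $q^{-1}(0)=\{0\}$, the map $\Phi$ is finite. Its local algebra $Q$ has basis $1,a,b,c,a^2,b^2$.

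We use Mather's criterion in the following form. For a family of maps $\psi:V\to W$ and a target point $y$ with scheme-theoretic fibre $Z$, put
$$N_y=\operatorname{coker}(d\psi:V\otimes\mathcal O_Z\to W\otimes\mathcal O_Z).$$
The multigerm over $y$ is stable if and only if the tangent space of the target surjects onto $N_y$. The kernel is then the tangent space of the isosingular locus.

In $W\otimes Q$ we have
$$a\,\partial_aq=(0,0,0,2a^2),\qquad b\,\partial_aq=(0,0,b^2,0),\qquad c\,\partial_aq=(0,c^2,0,0).$$
These and their permutations span $W\otimes Q_2$, while $T_0\mathcal Y$ spans $W\otimes Q_{\le1}$. So $\Phi$ is stable at the origin, and by homogeneity everywhere.

Translations of $V$ make $\Phi$ a trivial unfolding of a stable map $\mathbb C^{12}\to\mathbb C^{13}$. These dimensions are nice. So $\Phi$ has finitely many multigerm types, all weighted homogeneous.

Let $\mathcal Z\subset\mathcal Y$ be the image of the points of corank at least two. It has codimension at least 7, and $\Phi$ is Morin over $\mathcal U=\mathcal Y\setminus\mathcal Z$.

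Write $A(u)=\sum u_iA_i$, and choose a further general $A_0\in\mathbb H$. Let $F$ be the unfolding of $f_n$ obtained by pulling back $\Phi$ along
$$\rho(u,z,w,t)=\Big(A(u)+\sum z_j^2B_j+tA_0,\ w\Big).$$

**Lemma 4.1.** *The germ $f_n$ is $\mathcal A$-finite, $F$ is a stabilisation, and $\rho^{-1}(\mathcal Z)$ has codimension at least 7. The map $f_6$ is Morin off the origin.*

*Proof.* It suffices to show that each $\rho(\cdot,t)$ is transverse to the isosingular loci of $\Phi$, except at the origin when $t=0$. For the last assertion, note that the preimage of $\mathcal Z$ in the target of $f_6$ is then a cone of dimension zero.

Where $(u,z,t)\ne0$, transversality follows from Sard's theorem and homogeneity.

Now let $u=z=t=0$ and $0\ne w\in q(V)$. The involution $x\mapsto-x$ acts freely on $q^{-1}(w)$. So $N_{(0,w)}=N^+\oplus N^-$, with summands of the same dimension $e$. Stability of $\Phi$ says that $W\to N^+$ and $\mathbb H\to N^-$ are onto.

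The first surjection says that $(V\setminus0)/\pm1\to W\setminus0$ is stable. Hence $e\le3$, and the points $[w]\in\mathbb P(W)$ with a given $e$ form a set of dimension at most $3-e$. For each such point, the maps $A:\mathbb C^3\to\mathbb H$ that do not surject onto $N^-$ have codimension $4-e$. A general $A$ therefore surjects onto $N^-$ for every $w$, as required. ∎

We record two consequences of this proof.

- The map $q$ is generically two-to-one. So its fibres of length at least four lie over a set of dimension at most two.
- For every $v\ne0$, the linear map
$$\mathbb C^3\oplus V\to W,\qquad(u,m)\mapsto A(u)v+dq_m(v)\tag{5}$$
is onto. Indeed $dq_m(v)=dq_v(m)$, and $\operatorname{coker}dq_v$ is a quotient of $N^-$.

## 5. Proof of Theorem A

Put $\Pi=A(\mathbb C^3)\subset\mathbb H$, and regard the target of $f_6$ as $Y=\Pi\times W\subset\mathcal Y$. Let $X=\{g=0\}$ be its image and $U=Y\setminus0$. In this section $D^k$ and $H_k$ refer to $f_6$ over $U$, so they have dimension $7-k$. Sheaves are algebraic. A subscript on a cohomology group denotes the part of that weight, and exterior differentiation preserves weights.

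We shall find four classes on the double point space and show that the higher multiple point spaces do not kill them.

### 5.1. Double and triple points

No fibre contains a collinear subscheme of length three, since $q(v)\ne0$ for $v\ne0$. So for $k=2,3$, a point of $H_k$ spans an affine space $m+S\subset V$, where $m$ is its centroid and $\dim S=k-1$. This gives a map
$$\pi:H_k\to\operatorname{Gr}(k-1,V)\cong\mathbb P^2.$$
We have $\mathcal T=\mathcal O\oplus S^\vee$, and $L=\pi^*\mathcal O(1)$ is generated in weight $k-1$.

In (3) take $\Psi=q(x)+A(u)x-w$, and cancel the forms $dw$. We get
$$0\to W^*\otimes S\to\mathcal O^6\oplus(V^*\otimes S)\to\mathcal E\to0.\tag{6}$$
Here $\mathcal O^6=\langle du,dm\rangle$ and $W^*\otimes S$ are generated in weight 1, and $V^*\otimes S$ in weight 0. The component $W^*\otimes S\to\mathcal O^6$ is the transpose of (5).

**Lemma 5.1.** *We have $H^1(U,\mathcal A_2^2)_2=0$ and $\dim H^1(U,\mathcal A_2^3)_2=4$. Every class in the latter space is the restriction of a class in $H^1(\mathcal U,\mathcal A_2^3(\Phi))$.*

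*Proof.* Here $S=\mathcal O(-1)$. By (5), the kernel $E$ of $\mathcal O^6\to W(1)$ is a rank two bundle on $\mathbb P^2$, with
$$0\to W^*(-1)\to\mathcal O^6\to E^\vee\to0.\tag{7}$$
A length two subscheme $\{m\pm v\}$ is given by $S$, $m$ and $v^2\in S^{\otimes2}$. It lies in a fibre exactly when $(u,m)\in E$. Hence $H_2$ is the complement of the zero section in the total space $\bar H_2$ of $\mathcal O(-2)\oplus E$. The two summands have weights 2 and 1.

By (6), $\mathcal E$ extends to a bundle on $\bar H_2$, with
$$0\to V^*(-1)\to\mathcal E\to E^\vee\to0.$$
The zero section has codimension three, so we may compute $H^1$ on $\bar H_2$. The weight 2 part of $\pi_*(\bigwedge^j\mathcal E\otimes L)$ is an extension with the two pieces
$$\textstyle\bigwedge^jV^*\otimes E^\vee(1-j)\qquad\text{and}\qquad\bigwedge^{j-1}V^*\otimes E^\vee(2-j).$$
By (7), $H^1(E^\vee)=0$, the bundle $E^\vee(-1)$ has no cohomology, and
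$$H^1(E^\vee(-2))=W^*\otimes H^2(\mathbb P^2,\mathcal O(-3))\cong W^*.$$
This gives the two dimensions.

The same calculation applies to $\bar H_2(\Phi)$, with $\mathcal O^{15}$ in place of $\mathcal O^6$. Restriction to $\bar H_2$ induces the identity of $W^*$. Restricting the classes from $\bar H_2(\Phi)$ to its open part over $\mathcal U$ proves the last claim. ∎

**Lemma 5.2.** *Every element of $H^0(U,\mathcal A_3^2)_2$ is the residue of an element of $H^0(U,\mathrm{Fil}_3\Omega^5(\log X))_2$.*

*Proof.* By Miranda [Mi], a commutative algebra structure on $\mathbb C\oplus S^\vee$ with $S^\vee$ of trace zero is determined by its component $\nu:\operatorname{Sym}^2S^\vee\to S^\vee$. This component is an arbitrary element of
$$\mathcal R=\ker(\operatorname{Sym}^2S\otimes S^\vee\to S).$$
The bundle $\mathcal R$ has rank 4 and determinant $\mathcal O(-2)$.

The corresponding subscheme of $m+S$ lies in a fibre exactly when
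$$(A(u)+dq_m)|_S+\nu(q|_S)=0\quad\text{in }W\otimes S^\vee.$$
It lies over the origin exactly when $(u,m,\nu)=0$. So the threefold $\Gamma=H_3/\mathbb C^*$ lies in the $\mathbb P^9$-bundle of lines in $\mathcal O^6\oplus\mathcal R$. It is the zero scheme of a section of $W\otimes S^\vee\langle1\rangle$, where $\langle1\rangle$ is the relative hyperplane twist. Since $\Gamma$ has codimension 8, the section is regular. Its Koszul resolution gives
$$R\pi_*\mathcal O_\Gamma=\mathcal O,\qquad R\pi_*\mathcal O_\Gamma\langle-1\rangle=0,\qquad R\pi_*\mathcal O_\Gamma\langle-2\rangle=\mathcal O(-6)[-1].\tag{8}$$
The last line bundle is $\det(W^*\otimes S)\otimes\det\mathcal R$.

On $\Gamma$, sequence (6) becomes $0\to\mathcal E_1\to\mathcal E_0\to\mathcal E\to0$, with
$$\mathcal E_1=W^*\otimes S\langle-1\rangle,\qquad\mathcal E_0=\mathcal O^6\langle-1\rangle\oplus(V^*\otimes S).$$
The space in the lemma is $H^0(\Gamma,(\bigwedge^2\mathcal E)(1))$. Twist the resolution
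$$\textstyle0\to\operatorname{Sym}^2\mathcal E_1\to\mathcal E_1\otimes\mathcal E_0\to\bigwedge^2\mathcal E_0\to\bigwedge^2\mathcal E\to0$$
by $\mathcal O(1)$. Using (8) and $S=\Omega^1_{\mathbb P^2}(1)$, we find:

- $H^2((\operatorname{Sym}^2\mathcal E_1)(1))=0$, because $H^1(\mathbb P^2,S\otimes S(-5))=0$.
- $H^1(\mathcal E_1\otimes\mathcal E_0(1))=0$, because $H^0(\mathbb P^2,S(-5))=0$.
- $H^0((\bigwedge^2\mathcal E_0)(1))=H^0(\mathbb P^2,\bigwedge^2(V^*\otimes S)\otimes\mathcal O(1))=\operatorname{Sym}^2V^*$, because $S$ has no nonzero trace-free endomorphism.

So $\operatorname{Sym}^2V^*$ surjects onto our space. For $\lambda\in V^*$, the image of $\lambda^2$ is a multiple of
$$d\lambda(x_2-x_1)\wedge d\lambda(x_3-x_1).$$

Choose general coordinates on $W$. Then (2) is defined globally, with $Z=\{\Psi_1=\Psi_2=\Psi_3=0\}$ and $r=\Psi_4$. Up to a nonzero constant, the displayed form is the residue of $\gamma(1)\wedge\gamma(d\lambda)\wedge\gamma(d\lambda)$, which has weight 2. ∎

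### 5.2. Quadruple and quintuple points

For $k=4,5$, the space $D^k$ is the punctured cone over a smooth projective variety of pure dimension $6-k$.

**Lemma 5.3.** *$D^4$ is connected, and $H^1(D^4,\mathcal O)_0=0$.*

*Proof.* Let $C\subset V^4$ be the open set of affinely independent quadruples. For $(x_i)\in C$ there is a unique $A=\chi(x_1,\dots,x_4)\in\mathbb H$ such that $q(x_i)+Ax_i$ is independent of $i$. The map $\chi$ is homogeneous of degree one, and $\dim C=\dim\mathbb H=12$.

The map $\chi$ is dominant. Indeed, $(bc-a,\ ac-b,\ ab-c,\ a^2+b^2+c^2)$ sends the four points $x\in\{\pm1\}^3$ with $abc=1$ to $(0,0,0,3)$. It is immersive at these points, with linearly independent conormals $(2x,-1)$. So this quadruple is isolated in its fibre of $\chi$.

Choose a hypersurface complement $O\subset\mathbb P(\mathbb H)$ over which $\chi$ induces a finite étale cover $\tilde O\to O$. Then $\tilde O$ is open in $\mathbb P(V^4)$. Let $\tilde O_\Pi$ be its part over the plane $\mathbb P(\Pi)$. This is an open subset of the surface $D^4/\mathbb C^*$. We show that it is dense.

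Suppose that four distinct coplanar points lie in a fibre of $q+A$. Let $S$ be the direction of their plane, and let $(\lambda_i)$ be their affine dependence. Since no three are collinear,
$$\kappa=\sum\lambda_i(x_i-x_1)^2\in\operatorname{Sym}^2S$$
is nonzero. It lies in the kernel of $q:\operatorname{Sym}^2V\to W$, which is $\{\sum c_ie_i^2:\sum c_i=0\}$. So $\kappa$ is proportional to some $e_i^2-e_j^2$, and $S=\langle e_i,e_j\rangle$.

Quadruples in translates of $S$ depend on 9 parameters. Fixing $[\kappa]$ imposes 2 conditions, because its $GL(S)$-orbit is open. The quadruple determines $A|_S$, which leaves 4 parameters for $A$. These configurations therefore form a subset of $V^4\times\mathbb H$ of dimension at most 11.

The same bound holds for the points of $C$ that do not lie over $O$. For general $\Pi$, both sets meet $V^4\times(\Pi\setminus0)$ in dimension at most 2. The diagonals of $D^4$ and its part with $u=0$ also have dimension at most 2. This proves density.

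By the Zariski–Lefschetz theorem [HL], $\pi_1(O\cap\mathbb P(\Pi))\to\pi_1(O)$ is an isomorphism for general $\Pi$. Hence $\tilde O_\Pi$ is connected, and $H^1(\tilde O,\mathbb Q)\to H^1(\tilde O_\Pi,\mathbb Q)$ is an isomorphism of mixed Hodge structures. The weight one part of $H^1$ of a smooth variety is $H^1$ of any smooth compactification [D]. So $b_1(D^4/\mathbb C^*)=b_1(\mathbb P^{11})=0$, and therefore $H^1(D^4/\mathbb C^*,\mathcal O)=0$. ∎

**Lemma 5.4.** *$H^0(U,\mathcal A_5^0)_2=0$ and $H^0(U,\mathcal A_4^1)_2=0$.*

*Proof.* In Lemma 3.3, $P$ has generators of weights $0,1,1,1,2,2$, and the map $\mathcal K^\vee\to\mathcal K$ raises weights by $11-6=5$. Its determinant $\delta$ is therefore a section of $L^{-2}$ of weight
$$5(6-k)-14=16-5k.$$
It vanishes exactly where the fibre has length greater than $k$, which is a nowhere dense set.

If $s\ne0$ is a section of $L$ of weight $d$, then $s^2\delta$ is a nonzero function of weight $2d+16-5k$. This weight must be nonnegative. For $k=5$ we get $d\ge5$, which proves the first claim.

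For $k=4$, the function $s^2\delta$ vanishes over the point $u=0$, $w=(0,0,0,1)$, whose fibre consists of the six points $\pm e_i$. Since $D^4$ is connected, its weight must be positive. So
$$H^0(H_4,L)_d=0\quad\text{for }d\le2.$$
A homomorphism $\mathcal T\to L$ of weight 1 therefore kills $1,a,b,c$. These generate $\mathcal T$ on the dense set of affinely independent quadruples, so $H^0(\mathcal T^\vee\otimes L)_1=0$.

Also $H^1(\mathcal T^\vee\otimes L)_0=0$ by Lemma 5.3, since $\mathcal T^\vee\otimes L$ is a summand of $\mathcal O_{D^4}^{\oplus4}$. Now tensor (3) with $L$ and take weight 2. As $V^*$ has weight 1 and $W^*$ has weight 2, the three vanishings give $H^0(\mathcal A_4^1)_2=0$. ∎

### 5.3. Four elements of the Jacobian algebra

The graded pieces of $\mathrm{Fil}_1$ are free sheaves on the target and on the source. On both $U$ and $\mathcal U$ we have removed sets of codimension at least 6 from these spaces. So $H^1$ and $H^2$ of $\mathrm{Fil}_1$ vanish, and on both $U$ and $\mathcal U$
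$$H^1(\mathrm{Fil}_2\Omega^i(\log))=H^1(\mathcal A_2^{i-2}).$$
Put $\Xi=H^1(U,\mathrm{Fil}_2\Omega^5(\log X))_2$. By Lemma 5.1, $\dim\Xi=4$, the classes in $\Xi$ extend to $\mathcal U$, and
$$H^1(U,\mathrm{Fil}_2\Omega^4(\log X))_2=0.\tag{9}$$
By Lemmas 5.2 and 5.4, every weight 2 section of $\Omega^5(\log X)/\mathrm{Fil}_2$ over $U$ lifts to $\Omega^5(\log X)$. Hence $\Xi$ injects into $H^1(U,\Omega^5(\log X))$.

Let $\Theta_0$ be the sheaf of vector fields on $U$ that annihilate $g$. A logarithmic 5-form $\alpha$ determines $\xi\in\Theta_0$ by $\iota_\xi\mathrm{vol}=dg\wedge\alpha$. We claim that the induced map
$$\Xi\to H^1(U,\Theta_0)\quad\text{is injective.}\tag{10}$$
Let $\varepsilon$ be the Euler field, and compose with the map $\Theta_0\to\Omega^5(\log X)$ given by $\xi\mapsto\iota_\varepsilon\iota_\xi\mathrm{vol}/g$. The composite is
$$\alpha\mapsto(\deg g)\,\alpha-\frac{dg}{g}\wedge\iota_\varepsilon\alpha.$$
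Contraction with $\varepsilon$ preserves $\mathrm{Fil}_2$ and weights. So the second term vanishes on $\Xi$ by (9), which proves (10).

Let $\mathcal G$ be the reduced equation of the image of $\Phi$, with $\mathcal G|_Y=g$. Let $s_1,\dots,s_9$ be linear equations of $Y$ in $\mathcal Y$. The formula
$$\iota_\xi\mathrm{vol}=d\mathcal G\wedge\alpha\wedge ds_1\wedge\dots\wedge ds_9$$
sends logarithmic 5-forms on $\mathcal U$ to vector fields that are parallel to $Y$ and annihilate $\mathcal G$. On $U$ it restricts to the previous construction.

Extend a class in $\Xi$ to $\mathcal U$, and let $(\xi_{ij})$ be the resulting Čech cocycle of vector fields. Since $H^1(\mathcal U,\mathcal O)=0$, we can write $\xi_{ij}=\xi_j-\xi_i$ with each $\xi_i$ parallel to $Y$. The functions $\xi_i(\mathcal G)$ glue and extend to a polynomial $h$ on $\mathcal Y$. By construction,
$$h\in(\partial_u\mathcal G,\ \partial_w\mathcal G)\quad\text{locally on }\mathcal U,\tag{11}$$
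where $\partial_u$ denotes the derivatives along $\Pi$.

If $h|_Y=\eta(g)$ for a polynomial vector field $\eta$ on $Y$, then the fields $\xi_i|_U-\eta$ trivialise the class in $H^1(U,\Theta_0)$. By (10), a basis of $\Xi$ thus gives polynomials $h_1,\dots,h_4$ that satisfy (11) and whose restrictions to $Y$ are linearly independent modulo $J(g)$. Since $J(g)$ is homogeneous, they remain independent in the analytic local algebra $\mathcal O_{Y,0}/J(g)$.

Finally, apply §2 to $f_n$ and $F$, with $G=\mathcal G\circ\rho$. By (11), the class of $h_i\circ\rho$ in $R/J_y$ is supported on $\rho^{-1}(\mathcal Z)\subset\mathcal X$. By Lemma 4.1 and Proposition 2.1, it lies in $T$.

Since $\partial G/\partial z_j\in(z_j)$, setting $z=t=0$ defines a linear map
$$T/tT\to\mathcal O_{Y,0}/J(g),$$
where $g$ is still the equation for $f_6$. The four classes have independent images, so $\dim T/tT\ge4$. As $f_n$ is weighted homogeneous, the second term on the left of (1) vanishes. Hence $\tau(f_n)\ge\mu_I(f_n)+4$. ∎

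## 6. Proof of Theorem B

We may assume $n\ge3$. Use the notation of §2. By (1), it suffices to prove $T=0$.

Let $U$ now be a punctured neighbourhood of $0\in\mathbb C^{n+2}$. Stable maps $\mathbb C^n\to\mathbb C^{n+1}$ have corank two only in codimension 6. So in both cases of the theorem, $F$ is Morin over $U$. The spaces $D^k$ and $H_k$ now refer to $F$ over $U$, and have dimension $d_k=n+2-k$. Cohomology is taken in the limit over shrinking neighbourhoods.

### 6.1. Reduction to a vanishing statement

Let $\Theta$ be the sheaf of vector fields annihilating both $t$ and $G$. If $h\in R$ represents an element of $T$, then locally on $U$ we have $h=\xi_i(G)$ with $\xi_i(t)=0$. If $H^1(U,\Theta)=0$, the $\xi_i$ can be corrected so that they glue. The resulting field extends over the origin, so $h\in J_y$. It therefore suffices to prove $H^1(U,\Theta)=0$.

Near a point of $\mathcal X\cap U$, the map $F$ is a trivial unfolding of a weighted homogeneous multigerm. So there are logarithmic fields $\xi,\xi'$ with $\xi(t)=1$, $\xi'(t)=0$ and $\xi'(G)=G$. Put $\mathcal C^i=dt\wedge\Omega^i(\log\mathcal X)$. Then the following sequences are exact on $U$:
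$$0\to\mathcal C^{i-1}\to\Omega^i(\log\mathcal X)\to\mathcal C^i\to0,$$
$$0\to\mathcal C^0\to\mathcal C^1\to\dots\to\mathcal C^{n-1}\to\Theta\to0.$$
In the second, the maps are $(dG/G)\wedge$, and $\Theta$ is identified with $\ker(\mathcal C^n\to\mathcal C^{n+1})$ by contraction with $\mathrm{vol}/G$.

On $\mathcal X$, exactness follows by contracting with $\xi$ and $\xi'$ respectively. Off $\mathcal X$ the first sequence is clear. There the second comes from the Koszul complex of the $\partial G/\partial y_i$, whose zero set lies in the support of $\mathsf M$ and so has dimension at most one.

It is thus enough to show $H^{n-i}(U,\Omega^i(\log\mathcal X))=0$ for $0\le i\le n-1$. By Lemma 3.1, this follows from
$$H^{d_k-2-j}(U,\mathcal A_k^j)=0\qquad\text{for }k+j\le n-1.\tag{12}$$

Call a bundle on $H_k$ or $D^k$ *CM* if its $H^i$ vanishes for $1\le i\le d_k-2$. Then (12) holds whenever $\mathcal A_k^j$ is a summand of a bundle with a resolution of length at most $j$ by CM bundles. In particular it holds for $k=0,1$.

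### 6.2. Corank one

In corank one, divided differences extend $D^k$ over the origin as a complete intersection [MM]. So $\mathcal O_{D^k}$ is CM, and the conormal sequence resolves $\Omega^1_{D^k}$ by two free sheaves. Its $j$-th exterior power gives a free resolution of $\Omega^j_{D^k}$ of length $j$. This proves (12), and hence the corank-one case.

### 6.3. Dimensions $n\le5$

The remaining cases of (12) are $k=2$ with $j\le2$, $k=3$ with $j\le1$, and $(k,j)=(4,0)$.

Let $M$ denote the source germ of $F$, and put $N=n+1=\dim M$. Lemma 3.2, applied to the graph of $F$, gives $\det\mathcal E\cong L$. The alternating top forms are $\omega_{H_k}\otimes L^{-1}$, so $\omega_{H_k}\cong L^3$. All the bundles below extend coherently over the origin. Local duality gives
$$H^i(H_k,\mathcal F)^*\cong H^{d_k-1-i}(H_k,\mathcal F^\vee\otimes L^3),\qquad1\le i\le d_k-2.\tag{13}$$

**Double points.** On $M\times M$, let $\mathcal I$ be the ideal of the diagonal and let $\mathfrak a=(F(x_1)-F(x_2))$. Put $I=\mathcal I/\mathfrak a$.

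Remove the points over the origin, blow up the diagonal, and let $\mathcal O(1)$ be the ideal of the exceptional divisor. Then $D^2$ is the zero scheme of the regular section $F(x_1)-F(x_2)$ of $\mathcal O(1)^{N+1}$. The derived direct image of $\mathcal O(b)$ under the blow-up is as follows.

- For $b\ge1$ it is $\mathcal I^b$. This has depth at least $N+1$, so $H^i=0$ for $1\le i\le N-1$.
- For $1-N\le b\le0$ it is $\mathcal O$, so $H^i=0$ for $1\le i\le2N-2$.

For $2\le a\le N$, the Koszul resolution therefore gives
$$H^0(D^2,\mathcal O(a))=\mathcal I^a/\mathfrak a\mathcal I^{a-1}=\operatorname{Sym}^aI,\tag{14}$$
$$H^i(D^2,\mathcal O(a))=0\qquad\text{for }1\le i\le N-\max(a,3).\tag{15}$$
The direct image of $\mathcal O(a)$ on $H_2$ is $L^a\oplus L^{a+1}$. So $L^2,L^3,L^4$ are CM. By (13), so are $L,\mathcal O,L^{-1}$.

Since $\mathcal T=\mathcal O\oplus L$, Lemma 3.2 resolves $\mathcal A_2^j$ for $j\le2$ by sums of these last three bundles, with length $j$. This proves (12) for $k=2$.

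**Triple points** ($n\ge4$). Regard $\mathcal M=\mathcal O_{D^2}(2)$ as a sheaf on the punctured source via $x_1$. Being CM, it has a free resolution $0\to Q_1\to Q_0\to\mathcal M\to0$. The complex
$$\textstyle0\to\bigwedge^2Q_1\to Q_1\otimes Q_0\to\operatorname{Sym}^2Q_0\to\operatorname{Sym}^2\mathcal M\to0$$
is exact where $\mathcal M$ is cyclic, hence in codimension one. By the acyclicity lemma it is exact everywhere. So $H^i(\operatorname{Sym}^2\mathcal M)=0$ for $1\le i\le N-4$, and $H^0(\operatorname{Sym}^2\mathcal M)$ is spanned by products of sections of $\mathcal M$.

By the division used in Lemma 3.3, the ideal of the diagonal in $D^2\times_MD^2$ is $\mathcal O_{D^3}(-\Delta_{23})$. Twisting and taking invariants under $x_2\leftrightarrow x_3$ gives
$$0\to\mathcal T\otimes L^2\to\operatorname{Sym}^2\mathcal M\to\mathcal O_{D^2}(4)\to0.\tag{16}$$
The first term lives on $H_3$, with $\mathcal T$ viewed as the functions on $D^3$ symmetric in $x_2,x_3$.

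By (14), the last map is onto on global sections. With (15), this shows that $\mathcal T\otimes L^2$ is CM. By (13), so is $\mathcal T^\vee\otimes L$. Their summands $L^2$ and $L$ are CM too. Lemma 3.2 now proves (12) for $k=3$.

**Quadruple points** ($n=5$). Tensor (4) on $H_3$ with $L$. The sheaf $\mathcal N\otimes L$ consists of the functions on $D^4$ that vanish on all diagonals and alternate in $x_1,x_2,x_3$. So it has $\mathcal A_4^0$ as a summand. By (13), it suffices to show
$$H^1(H_3,\mathcal K\otimes L^a)=0\qquad\text{for }a=1,2.$$
Since $L^a$ is CM, this follows from the next claim.

*Claim. For $a=1,2$, the space $H^0(H_3,\mathcal T\otimes L^a)$ is spanned by the products $c(x_1)s$ with $c\in\mathcal O_M$ and $s\in H^0(L^a)$.*

Let $1,b_1,\dots,b_r$ be minimal generators of $\mathcal O_M$ over the target ring. The differences $b_j(x_2)-b_j(x_1)$ generate $I$ over the functions of $x_1$. Let $\delta_{ij}\in H^0(H_3,L)$ be the determinant of the values of $1,b_i,b_j$ at $x_1,x_2,x_3$.

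*Proof for $a=1$.* Sequence (4) with $k=1$, where $\mathcal K$ is free, shows that $I$ surjects onto $H^0(D^2,\mathcal O(1))$. With $k=2$, pulling back to $D^2$ gives
$$0\to\mathcal K\to\mathcal O^r\to\mathcal O(1)\to0,$$
$$\textstyle0\to\mathcal K^\vee(1)\to\mathcal K(1)\to\mathcal O_{D^3}(-\sum\Delta_{ij})\to0.$$
Since $\mathcal O$ and $\mathcal O(1)$ are CM, $H^1(\mathcal K^\vee(1))=0$. By (14), $H^0(\mathcal K(1))$ is a quotient of $\ker(I^r\to\operatorname{Sym}^2I)$. This kernel is generated by the Koszul relations, and these map to the $\delta_{ij}$.

So every section of $\mathcal T\otimes L\subset\mathcal O_{D^3}(-\sum\Delta_{ij})$ is a sum of terms $c(x_1)c'(x_2)\delta_{ij}$. Antisymmetrise in $x_2,x_3$, and use $c'(x_2)+c'(x_3)=\operatorname{tr}c'-c'(x_1)$. This proves the case $a=1$.

*Proof for $a=2$.* The space $H^0(\operatorname{Sym}^2\mathcal M)$ is spanned by the products $(\alpha\beta)\cdot(\gamma\eta)$ with $\alpha,\beta,\gamma,\eta\in I$. Let $R_0$ be the span of the differences
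$$(\alpha\beta)\cdot(\gamma\eta)-(\alpha\gamma)\cdot(\beta\eta).$$
Modulo $R_0$ the product is symmetric in its four arguments, and hence balanced over $\mathcal O_{M\times M}$. So $H^0(\operatorname{Sym}^2\mathcal M)/R_0$ is a quotient of $\operatorname{Sym}^4I$. By (14) and (16), it follows that $R_0=H^0(\mathcal T\otimes L^2)$.

Write $\alpha_i=\alpha(x_1,x_i)$, and similarly for the others. As a function on $D^3$, the displayed difference is
$$(\alpha_2\eta_3-\alpha_3\eta_2)(\beta_2\gamma_3-\beta_3\gamma_2).$$
Each factor is a sum of terms $c(x_1)\delta_{ij}$. This proves the claim, and with it (12) and Theorem B. ∎
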